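\documentclass[10pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\vs}{\langle v_*\rangle}
\newcommand{\nn}{\mathbf{n}}

\begin{document}

\title[The Boltzmann equation in an exterior domain]{Stationary solutions for the Boltzmann equation in an exterior domain at all Mach and Knudsen numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stationary hard-sphere Boltzmann equation outside a bounded body in $\R^3$, with prescribed inflow on the body and a prescribed Maxwellian at infinity. A mild solution is shown to exist for every Mach number, every Knudsen number and all inflow data with finite flux of relative entropy, without any truncation of the collision kernel.
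\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the exterior problem for the stationary Boltzmann equation
\begin{equation}\label{BE}
v\cdot\nabla_xF=\frac1\kappa Q(F,F),\qquad (x,v)\in\Omega\times\R^3,
\end{equation}
where $\Omega=\R^3\setminus\overline{\mathcal O}$ and the body $\mathcal O$ is a bounded open set with $C^1$ boundary. The distribution is prescribed for the molecules leaving the body, and at infinity:
\begin{equation}\label{BC}
F=F_b\quad\text{on }\gamma_-,\qquad F\to M\quad\text{as }|x|\to\infty.
\end{equation}
Here $\gamma_-=\{(x,v):x\in\partial\Omega,\ v\cdot\nn(x)>0\}$, the unit normal $\nn$ points into the gas, $\kappa>0$ is the Knudsen number, and
\[
M(v)=\frac{\rho_\infty}{(2\pi T_\infty)^{3/2}}\exp\Big(-\frac{|v-U_\infty|^2}{2T_\infty}\Big),\qquad \rho_\infty,T_\infty>0,
\]
is a uniform stream of Mach number $|U_\infty|/\sqrt{5T_\infty/3}$. The hard-sphere collision operator is $Q=Q^+-Q^-$, with
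\begin{gather*}
Q^+(f,f)=\int_{\R^3}\int_{S^2}Bf'f_*'\,d\omega dv_*,\qquad Q^-(f,f)=f\nu[f],\qquad \nu[f]=\int_{\R^3}\int_{S^2}Bf_*\,d\omega dv_*,\\
B=|(v-v_*)\cdot\omega|,\qquad v'=v-((v-v_*)\cdot\omega)\omega,\qquad v_*'=v+v_*-v'.
\end{gather*}
As usual, $f_*,f',f_*'$ are the values of $f$ at $v_*,v',v_*'$. Collisions conserve mass, momentum and energy, and they produce entropy at the rate
\[
D(f)=-\int_{\R^3}Q(f,f)\ln f\,dv=\frac14\iiint B\,(f'f_*'-ff_*)\ln\frac{f'f_*'}{ff_*}\,d\omega dv_*dv\ge0 .
\]

Problem \eqref{BE}--\eqref{BC} is the standard model for the flow of a vapor past its condensed phase \cite{So}. For the incompressible Navier--Stokes equations, Leray \cite{Le} solved the three-dimensional exterior problem at every Reynolds number. The viscous dissipation is bounded, and the Sobolev inequality then forces the velocity to approach the prescribed limit in $L^6$. For the Boltzmann equation, the existence results in exterior domains that we know of are perturbative. Ukai and Asano \cite{UA1,UA2} constructed a stable flow past a convex body when the Mach number is small, and Ukai, Yang and Zhao \cite{UYZ} allowed more general boundary conditions in the same regime. Far from equilibrium the entropy production is still bounded. But it vanishes on all local Maxwellians, so it does not directly bound the density or single out the state at infinity.

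We prove a counterpart of Leray's theorem for \eqref{BE}--\eqref{BC}. Our use of a determinant resembles an idea of Bang and Yun \cite{BY}, who treated the ellipsoidal BGK model in a slab at large Knudsen number. They bound a determinant of moments from below by the product of two opposite beams,
\[
\Big(\int f\,dv\Big)\Big(\int f|v|^2dv\Big)-\Big(\int fv_1dv\Big)^2\ge4\Big(\int_{v_1>0}f|v_1|dv\Big)\Big(\int_{v_1<0}f|v_1|dv\Big),
\]
and follow each beam back to the boundary data. The corresponding formula for three beams is
\begin{equation}\label{beams}
\det\int v\otimes v\,g\,dv=\frac16\iiint\det(\xi_1,\xi_2,\xi_3)^2g(\xi_1)g(\xi_2)g(\xi_3)\,d\xi_1d\xi_2d\xi_3 .
\end{equation}
We take for $g$ a measure of the deviation of $F$ from $M$, which vanishes for molecules arriving from infinity. A point where the gas is far from $M$ is then crossed by three transversal beams of $g$, and each beam must have been created by the body or by collisions. Serre's determinant inequality \cite{S1,S2} bounds the volume of such points by the total momentum put into the beams. Our main new estimate, Proposition \ref{key}, bounds this momentum by the entropy production and the determinant itself. Together they play the role of the Sobolev inequality.

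We mention some other related work. Maslova \cite{M1,M2} studied stationary problems at large Knudsen number and in unbounded domains. The Navier--Stokes limit of the flow past a body, at small Mach and Knudsen numbers, is treated in \cite{EGM,GJ}. For large data, Arkeryd and Nouri obtained solutions in a slab \cite{AN1}, between two cylinders \cite{AN3}, and in bounded convex domains when collisions involving small velocities are suppressed \cite{AN2}. The use of the entropy production in place of an entropy bound comes from their work. Our passage to the limit adapts the methods of DiPerna and Lions \cite{DL} and Lions \cite{Li}.

\subsection{Notations}
\begin{itemize}
\item $\vv=(1+|v|^2)^{1/2}$ and $\|f\|_{L^1_k}=\int\vv^k|f|\,dv$. For $f\ge0$ we put
\[
N(f)=\int\vv f\,dv,\qquad E(f)=\int|v|^2f\,dv .
\]
\item $d\mu=B\,d\omega dv_*dv$. We have $\int B\,d\omega=2\pi|v-v_*|\le2\pi\vv\vs$. Under $B\,d\omega$, the velocity $v'$ is uniformly distributed on the sphere with diameter $[v,v_*]$. In Carleman's variables $v'=v+y$, $v_*'=v+z$, $v_*=v+y+z$,
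\begin{equation}\label{Carleman}
B\,d\omega dv_*=2\delta(y\cdot z)\,dydz .
\end{equation}
``By symmetry'' refers to the invariance of $\mu$ under each of the exchanges $v\leftrightarrow v_*$, $v'\leftrightarrow v_*'$ and $(v,v_*)\leftrightarrow(v',v_*')$.
\item When $f$ is understood, $a=f'f_*'$, $b=ff_*$ and $\Delta=(a-b)\ln(a/b)\in[0,\infty]$, with $\Delta=0$ if $a=b$. Thus $\int\Delta\,d\mu=4D(f)$.
\item A \emph{chord} of a domain is a connected component of its intersection with a line $x+\R v$. By Sard's theorem, almost every line crosses a compact $C^1$ boundary transversally at finitely many points. Boundary values are taken along chords.
\item $C$ and $c$ are positive constants. In Sections 3--5 they depend only on $M$ and on any indicated parameters.
\end{itemize}

Section 2 contains the main theorem. Approximate solutions are constructed by a fixed point argument in Section 3. Section 4 proves the main estimate, which involves only the velocity variable. We deduce uniform bounds in Section 5 and pass to the limit in Section 6.

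\section{Main result}
The inflow data enter only through their flux of relative entropy:
\[
H_b=\int_{\gamma_-}h(F_b)\,|v\cdot\nn|\,dSdv,\qquad h(f)=f\ln\frac fM-f+M\ge0 .
\]
Let $t_b(x,v)=\inf\{s>0:x-sv\notin\Omega\}\in(0,\infty]$.

\begin{definition}
A measurable $F\ge0$, with $F(x,\cdot)\in L^1_2$ for almost every $x$, is a \emph{mild solution} of \eqref{BE}--\eqref{BC} if the following holds for almost every $(x,v)$. The functions $s\mapsto Q^\pm(F,F)(x-sv,v)$ are integrable on bounded subintervals of $(0,t_b)$, and
\begin{align*}
F(x,v)&=F_b(x-t_bv,v)+\frac1\kappa\int_0^{t_b}Q(F,F)(x-sv,v)\,ds&&\text{if }t_b<\infty,\\
F(x,v)&=M(v)+\lim_{T\to\infty}\frac1\kappa\int_0^{T}Q(F,F)(x-sv,v)\,ds&&\text{if }t_b=\infty .
\end{align*}
\end{definition}

\begin{theorem}\label{Main}
Let $M$ be any Maxwellian, let $\kappa>0$, and let $F_b\ge0$ satisfy $H_b<\infty$. Then \eqref{BE}--\eqref{BC} has a mild solution $F$ such that
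\begin{gather}
\int_\Omega D(F)\,dx\le\kappa H_b,\label{m1}\\
\int_\Omega\min\big\{1,\|F(x,\cdot)-M\|_{L^1_1}\big\}^6dx\le C(H_b+H_b^6),\label{m2}\\
\int_{\Omega\cap\mathcal B}E(F)\,dx\le CL^3+CL(H_b+H_b^4)\quad\text{for every ball $\mathcal B$ of radius $L$}.\label{m3}
\end{gather}
The constant $C$ depends only on $M$ and $\kappa$. Moreover, $F(x+sv,v)\to M(v)$ as $s\to\pm\infty$, for almost every $(x,v)$.
\end{theorem}

\begin{remark}
(1) The stream may be at rest, subsonic, sonic or supersonic. The body need not be convex or connected.

\noindent(2) The hypothesis holds for the complete condensation condition
\[
F_b(x,v)=\frac{\rho_w(x)}{(2\pi T_w(x))^{3/2}}e^{-|v|^2/(2T_w(x))}
\]
whenever $\rho_w\ge0$, $T_w>0$ and $1/T_w$ are bounded. The case $\rho_w=0$ is an absorbing body.

\noindent(3) The proof also gives $Q^\pm(F,F)/(1+F)\in L^1_{loc}(\overline\Omega\times(\R^3\setminus\{0\}))$. Hence the renormalized equation of \cite{DL} for $\ln(1+F)$ holds for $v\ne0$.

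\noindent(4) We do not prove uniqueness, strict positivity or the local conservation laws. The density is finite almost everywhere and satisfies \eqref{m2}, but we do not prove that it is locally integrable. Reflecting walls are not covered, since we have no a priori bound for the entropy flux that they emit.
\end{remark}

\section{Fixed point set-up}
After a dilation of $x$ we may assume $\kappa=1$. For large integers $n$, let $\Omega_n=\Omega\cap\{|x|<n\}$ and consider
\begin{equation}\label{approx}
v\cdot\nabla_xF=\theta_n(F)Q(F,F)+\frac{\vv}{n}(M-F)\quad\text{in }\Omega_n,\qquad\theta_n(f)=\frac1{1+N(f)/n}.
\end{equation}
The inflow data are $F_b$ on the body and $M$ on $\{|x|=n\}$. We write $\Gamma_n^+$ for the outgoing part of $\partial\Omega_n\times\R^3$, and set
\[
\mathcal H(G)=\int_{\Omega_n}\int_{\R^3}\vv h(G)\,dvdx,\qquad\mathcal C_0=\{G\ge0:\ \mathcal H(G)\le nH_b\}.
\]
The set $\mathcal C_0$ is convex and weakly compact in $L^1(\vv\,dvdx)$. By Young's inequality
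\begin{equation}\label{Young}
fs\le h(f)+M(e^s-1),
\end{equation}
its elements satisfy $\iint\vv^3G<\infty$. With $\Lambda=2\pi n$, define
\[
\mathcal Jf=f+\frac{\theta_n(f)}{\Lambda\vv}Q(f,f).
\]
Let $\mathcal LG$ be the solution, obtained by integration along chords, of
\[
v\cdot\nabla_xF=\vv\big\{n^{-1}(M-F)+\Lambda(G-F)\big\}
\]
with the above inflow data. Fixed points of $\Phi=\mathcal L\mathcal J$ solve \eqref{approx}.

We first record the known results and the elementary inequalities that we need.

\begin{lemma}\label{known}
\emph{(1) \cite{S1,S2}} Let $A\in L^1(\R^3)$ be a compactly supported field of symmetric positive semidefinite $3\times3$ matrices. If its row-wise divergence is a finite measure of total variation $\Sigma$, then $\int\sqrt{\det A}\,dx\le C\Sigma^{3/2}$.

\emph{(2) \cite{Bu,Ga}} For Borel sets $G\subset\R^3$, $\int_{S^2}\operatorname{area}(G\cap\omega^\perp)^3d\omega\le C|G|^2$.

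\emph{(3) \cite{GS}} If $G_k(x,v)$ is weakly relatively compact in $L^1_{loc}$ and $v\cdot\nabla_xG_k$ is bounded in $L^1_{loc}$, then $\int G_k\varphi\,dv$ is relatively compact in $L^1_{loc}$ for every $\varphi\in C_c(\R^3)$.

\emph{(4) \cite{Li,BD}} If the functions $f_k(v)$ are uniformly bounded and supported in a fixed ball, then $Q^+(f_k,f_k)$ is bounded in $H^1(\R^3)$.

\emph{(5) \cite{Gr}} The operator $\mathcal K\varphi=\nu[M]^{-1}\iint BM_*(\varphi_*+\varphi'+\varphi_*')\,d\omega dv_*$ is compact on $L^2(\nu[M]M\,dv)$.
\end{lemma}

\begin{lemma}\label{elem}
\emph{(1)} For every $\tau>0$,
\begin{equation}\label{ab}
|a-b|\le\Delta/\tau+(e^\tau-1)\min\{a,b\}.
\end{equation}
In particular, $\max\{a,b\}\le\Delta+e\min\{a,b\}$.

\emph{(2)} If $|v|\le R$ and $G\subset\R^3$, then
\[
\int_{|v_*|\le R}\int_{S^2}B\big\{1_G(v')+1_G(v_*')\big\}d\omega dv_*\le C_R\,|G\cap\{|\xi|\le2R\}|^{1/2}.
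\]

\emph{(3)} If $G\subset\{|\xi|\le R\}$ and $|G|\ge\delta$, then $\nu[1_G]\ge c_{R,\delta}\vv$.
\end{lemma}
\begin{proof}
For (1), distinguish the cases $|\ln(a/b)|\ge\tau$ and $|\ln(a/b)|<\tau$. By \eqref{Carleman}, the integral in (2) is at most $C_R\int_{G\cap\{|v'|\le2R\}}|v-v'|^{-1}dv'$, and we apply the Cauchy--Schwarz inequality. For (3), at least half of $G$ lies at distance at least $c\delta^{1/3}$ from $v$, and all of $G$ lies at distance at least $|v|-R$.
\end{proof}

\begin{proposition}\label{fixed}
Problem \eqref{approx} has a solution $F_n\in\mathcal C_0$, and
\begin{equation}\label{entropy}
\int_{\Omega_n}\theta_n(F_n)D(F_n)\,dx+\frac1n\mathcal H(F_n)+\int_{\Gamma_n^+}h(F_n)|v\cdot\nn|\,dSdv\le H_b .
\end{equation}
\end{proposition}
\begin{proof}
(i) \emph{$\mathcal J$ maps $\mathcal C_0$ into itself.} This is a weighted form of the classical entropy inequality for the Wild convolution. Let $\int\vv h(f)dv<\infty$ and $N=N(f)>0$, and put
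\[
P(v,v_*)=b+\frac{\theta_n(f)N}{\Lambda\vv\vs}\int_{S^2}B(a-b)\,d\omega .
\]
Since $\theta_nN\le n$, $P$ is a convex combination of $b$ and the values of $a$. It is symmetric and $\int P\vs dv_*=N\mathcal Jf$. Hence $\mathcal Jf\ge0$ and $N(\mathcal Jf)=N$. We claim that
\[
2N\int\vv\mathcal Jf\ln\frac{\mathcal Jf}{M}dv\le\iint\vv\vs P\ln\frac{P}{MM_*}dvdv_*\le2N\int\vv f\ln\frac fMdv .
\]
The first inequality says that the entropy of $P$ relative to $\mathcal Jf\otimes\mathcal Jf$ is nonnegative. The second follows from Jensen's inequality, the identity $M'M_*'=MM_*$ and symmetry. Therefore $\int\vv h(\mathcal Jf)dv\le\int\vv h(f)dv$.

(ii) \emph{$\mathcal L$ maps $\mathcal C_0$ into itself.} The function $F=\mathcal LG$ is positive inside the chords. By convexity,
\[
v\cdot\nabla_xh(F)\le\vv\big\{-n^{-1}h(F)+\Lambda(h(G)-h(F))\big\}.
\]
Hence $(n^{-1}+\Lambda)\mathcal H(F)\le H_b+\Lambda nH_b$, that is, $F\in\mathcal C_0$.

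(iii) \emph{The fixed point.} As $\mathcal L$ is affine and continuous, $\mathcal C=\mathcal L\mathcal C_0$ is convex and weakly compact. Its weak topology is metrizable, $\Phi(\mathcal C)\subset\mathcal C$, and $v\cdot\nabla_x$ is bounded in $L^1$ on $\mathcal C$.

Let $G_k\rightharpoonup G$ in $\mathcal C$. By Lemma \ref{known}(3) and weak compactness, $N(G_k)\to N(G)$ in $L^1(\Omega_n)$. Along a subsequence, we also have $\vv G_k(x,\cdot)\to\vv G(x,\cdot)$ narrowly for almost every $x$. For $\varphi\in C_c(\R^3)$, the quantity $\int Q(f,f)\varphi\,dv$ is the integral of a bounded continuous function against $\vv f\otimes\vs f_*$. So $\theta_n(G_k)\int Q(G_k,G_k)\varphi\,dv$ converges almost everywhere to the same expression for $G$. It converges in $L^1$ too, being dominated by $C_\varphi nN(G_k)$. Since $\mathcal JG_k\in\mathcal C_0$, it follows that $\mathcal JG_k\rightharpoonup\mathcal JG$. Thus $\Phi$ is weakly continuous on $\mathcal C$, and the Schauder--Tychonoff theorem gives a fixed point $F=F_n$.

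(iv) \emph{The entropy inequality.} Put $l=\ln(F/M)$. Along almost every chord,
\[
v\cdot\nabla_xh(F)=\theta_nQ^+l-\theta_nQ^-l-n^{-1}\vv(F-M)\,l .
\]
The function $\theta_nQ^-|l|\le\Lambda\vv F|l|$ is integrable. So is $\theta_nQ^+l_+\le\Lambda\vv(\mathcal JF)l_+$, by \eqref{Young}. The remaining terms are nonpositive, and integration along chords shows that they are integrable as well, because $H_b<\infty$. Hence $(a+b)|l|\in L^1(\mu)$ for almost every $x$, and symmetry gives $\int Q\,l\,dv=-D(F)$. Since $(F-M)l\ge h(F)$, we obtain \eqref{entropy}.
\end{proof}

\section{The entropy production controls the transfer of momentum}
In this section $f=f(v)$ is a nonnegative function in $L^1_2$. We fix the threshold $W=e^2(\sup M)^{1/2}\sqrt M\ge e^2M$ and measure the deviation of $f$ from $M$ by
\[
u=\min\Big\{1,\Big|\ln\frac fM\Big|\Big\},\qquad\lambda=\int uM\,dv,\qquad g=(f-W)_++M^2u^4 .
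\]
The momentum flux of $g$, and the associated determinant, are
\[
A=\int v\otimes v\,g\,dv,\qquad Y=\sqrt{\det A}.
\]
The momentum that collisions transfer to the two parts of $g$ is estimated by
\[
S_1=\Big|\int_{f>W}v\,Q(f,f)\,dv\Big|,\qquad S_2=\int_{u<1}|v|Mu^3|Q(f,f)|\,dv .
\]
We usually omit the argument $f$ of these quantities and of $D$, $E$, $N$. Our aim is the following estimate.

\begin{proposition}\label{key}
If $0\le f\in L^1_2$ and $D<\infty$, then
\begin{gather}
S_1+S_2\le C\big(D+D^{2/5}Y^{3/5}\big),\label{key1}\\
\min\{1,\|f-M\|_{L^1_1}\}^6+\int u^6M\,dv\le C\Big(Y+\frac{D}{1+N}\Big).\label{key2}
\end{gather}
\end{proposition}

The proof rests on five lemmas. Lemmas \ref{det} and \ref{rev} serve far from $M$, and Lemmas \ref{coer}--\ref{near} serve near $M$. Let
\[
m_f(s)=|\{f>s\}|,\qquad p(f)=\int_0^\infty m_f(s)^{5/3}ds,\qquad\text{so that}\quad m_f(s)\le(p/s)^{3/5}.
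\]

\begin{lemma}\label{det}
We have $A\ge c\lambda^4\,\mathrm{Id}$, and hence $Y\ge c\lambda^6$. Moreover, $p\le CE$ and $p\le C(1+Y)^{2/3}$.
\end{lemma}
\begin{proof}
For a unit vector $\xi$, H\"older's inequality gives
\[
\lambda\le\Big(\int(v\cdot\xi)^2M^2u^4dv\Big)^{1/4}\Big(\int|v\cdot\xi|^{-2/3}M^{2/3}dv\Big)^{3/4}\le C(\xi\cdot A\xi)^{1/4}.
\]
Since $\int_G|v|^2dv\ge c|G|^{5/3}$ for every set $G$, we have $p(\varphi)\le CE(\varphi)$ for all $\varphi\ge0$. If $\varphi\neq0$, a linear change of variables of determinant one makes $\int v\otimes v\,\varphi\,dv$ a multiple of the identity. It preserves both $p(\varphi)$ and the determinant of this matrix. Thus $p(\varphi)\le C(\det\int v\otimes v\,\varphi\,dv)^{1/3}$, and in particular $p((f-W)_+)\le CY^{2/3}$. We conclude with $m_f(2s)\le m_{(f-W)_+}(s)+m_W(s)$.
\end{proof}

By \eqref{ab}, the collisions that are not controlled by the entropy production are counted by $\min\{a,b\}$. This leads to the quantity
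\[
I(f)=\int\min\{1,|v|\}\,e^{2\vv}\min\{W(v)f_*,\,f'f_*'\}\,d\mu .
\]
Clearly $I\le CN$. The next bound remains useful when the density is arbitrarily large.

\begin{lemma}\label{rev}
We have
\begin{equation}\label{Ibound}
I\le C(1+Y)^{14/15}\ln^2\big(2+\min\{E,N\}\big).
\end{equation}
If $E(f_k)$ is bounded and $f_k\to0$ locally in measure, then $I(f_k)\to0$.
\end{lemma}
\begin{proof}
(i) For Borel sets $G_1,G_2$, polar coordinates give
\[
\int_{G_1}\int_{G_2}\delta(y\cdot z)\,dzdy=\int_{S^2}\Big(\int_0^\infty1_{G_1}(r\omega)\,r\,dr\Big)\operatorname{area}(G_2\cap\omega^\perp)\,d\omega\le C|G_1|^{2/3}|G_2|^{2/3}.
\]
Here we used H\"older's inequality, Lemma \ref{known}(2) and $(\int1_{G_1}r\,dr)^{3/2}\le C\int1_{G_1}r^2dr$. By \eqref{Carleman} and symmetry,
\[
\mu\{v'\in G_1,\ v_*'\in G_2,\ v_*\in G_3\}\le C|G_1|^{2/3}|G_2|^{2/3}|G_3| .
\]
Let $\sigma>0$ and $\varphi\ge0$. The set $\{(s,t):0<s<\varphi',\ 0<t<f_*',\ st<\sigma f_*\}$ contains a rectangle of area $\min\{\sigma f_*,\varphi'f_*'\}$. Therefore, by H\"older's inequality in $t$,
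\begin{equation}\label{tri}
\begin{split}
\int\min\{\sigma f_*,\varphi'f_*'\}\,d\mu&\le C\int_0^\infty\!\!\int_0^\infty m_\varphi(s)^{2/3}m_f(t)^{2/3}m_f(st/\sigma)\,dtds\\
&\le C\sigma^{3/5}p(f)\,q(\varphi),\qquad q(\varphi):=\int_0^\infty s^{2/5}m_\varphi(s)^{2/3}\frac{ds}s .
\end{split}
\end{equation}

(ii) For $j\in\mathbb Z$, let $\varphi_j=f1_{2^j<|v|\le2^{j+1}}$ and $E_j=E(\varphi_j)$. Then
\[
m_{\varphi_j}(s)\le C\min\big\{2^{3j},\ (p/s)^{3/5},\ 2^{-2j}E_j/s\big\}.
\]
With $\tau=2^{5j}s$, this reads
\begin{equation}\label{dom}
s^{2/5}m_{\varphi_j}(s)^{2/3}\le C\min\big\{\tau^{2/5},\ p^{2/5},\ E_j^{2/3}\tau^{-4/15}\big\}.
\end{equation}
Splitting the integral at $\tau=1$ and $\tau=(2+E_j)^{5/2}$, we get
\begin{equation}\label{qj}
q(\varphi_j)\le C(1+p)^{2/5}\ln(2+E_j).
\end{equation}

(iii) By symmetry we may restrict $I$ to $|v'|\ge|v_*'|$. There $|v|\le\sqrt2|v'|$, by conservation of energy. For $i=1,2,\dots$, consider the shell $i-1\le|v|<i$, on which $W\le\sigma_i:=Ce^{-ci^2}$. Let $L\ge2$. The region $|v'|\le2iL$ is estimated by \eqref{tri} with $\varphi=\varphi_j$, $2^j<2iL$.

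In the region $|v'|>2iL$ we have $|v_*|>iL$. The integral of $Wf_*$ over it is thus at most $C\sigma_ii^3\min\{E/L,N\}$. The integral of $f'f_*'$ over it is at most $CiN^2/L$. Indeed, for fixed $(v',v_*')$, the velocity $v$ is uniformly distributed with total mass $2\pi r$ on a sphere of diameter $r=|v'-v_*'|$, so $\{|v|<i\}$ has mass at most $C\min\{r,i^2/r\}\le Ci$. Taking the geometric mean of the two bounds that contain $N$, we arrive at
\begin{equation}\label{Isum}
I\le Cp\sum_{i\ge1}e^{2i}\sigma_i^{3/5}\sum_{2^j<2iL}\min\{1,2^j\}\,q(\varphi_j)+C\min\Big\{\frac EL,\frac{N^{3/2}}{L^{1/2}}\Big\}.
\end{equation}
Choose $L=(2+\min\{E,N\})^3$. In the inner sum $E_j\le4iL\min\{E,N\}$, so by \eqref{qj} this sum is at most $C(1+p)^{2/5}\ln^2(iL)$. Hence $I\le C(1+p)^{7/5}\ln^2L$, and \eqref{Ibound} follows from Lemma \ref{det}.

For the last assertion, $p(f_k)\le CE(f_k)$ is bounded. The corresponding $q(\varphi_j)$ are uniformly bounded, and for each $j$ they tend to zero by \eqref{dom} and dominated convergence. We let $k\to\infty$ and then $L\to\infty$ in \eqref{Isum}.
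\end{proof}

\begin{lemma}\label{coer}
For $2\le r<\infty$, we have $\int u^r\vv M\,dv\le C_r(\lambda^r+D)$.
\end{lemma}
\begin{proof}
Put $\zeta=\min\{1,|\ln(a/b)|\}$ where $u_*,u',u_*'$ are all less than $1$, and $\zeta=0$ elsewhere. Since $MM_*=M'M_*'$,
\[
u\le u_*+u'+u_*'+\zeta .
\]
Where $\zeta\ne0$ we have $a\ge e^{-2}MM_*$ and $\Delta\ge ca\zeta^2$. Hence $MM_*\zeta^r\le C\Delta$. We average the displayed inequality against $BM_*d\omega dv_*/\nu[M]$ and use Jensen's inequality. With norms taken in $L^r(\nu[M]M\,dv)$, this gives
\[
\|u\|_r\le\|\mathcal Ku\|_r+CD^{1/r}.
\]
The operator $\mathcal K$ is compact on $L^2$ and bounded on $L^\infty$, so it is compact on $L^r$ by interpolation. A bounded sequence in $L^r$ that tends to zero in $L^1(M\,dv)$ tends weakly to zero. Arguing by contradiction, we obtain $\|\mathcal K\varphi\|_r\le\frac12\|\varphi\|_r+C_r\int|\varphi|M\,dv$ for all $\varphi\in L^r$. The lemma follows, since $\nu[M]$ is comparable to $\vv$.
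\end{proof}

Let $X=\{f>eM\}$ and $\eta=\int_X\vv f\,dv$. Note that $N\le C+\eta$.

\begin{lemma}\label{tail}
There is $\varepsilon_0\in(0,1)$ such that $\lambda,D\le\varepsilon_0$ implies $\eta\le C(D+\lambda^{18})\le1$.
\end{lemma}
\begin{proof}
By Lemma \ref{coer}, $\gamma:=\int_{u=1}\vv M\,dv\le C(D+\lambda^{18})$. For small $\varepsilon_0$, the set $G=\{|v_*|\le1,\ u_*<1\}$ fills at least half of the unit ball, and $f\ge c$ on $G$. Put $\eta(R)=\int_{X\cap\{|v|\le R\}}\vv f\,dv$, and let $20\le R_0\le R$.

(i) \emph{Large velocities.} Let $\mathcal S$ be the set of collisions with
\[
v\in X,\quad R_0<|v|\le R,\quad v_*\in G,\quad|v'-v_*|,\,|v_*'-v_*|\ge\tfrac12|v-v_*| .
\]
The last condition retains half of the measure $B\,d\omega$, and it implies $|v|/3\le|v'|,|v_*'|\le|v|$. By Lemma \ref{elem}(1),
\[
c\{\eta(R)-\eta(R_0)\}\le\int_{\mathcal S}b\,d\mu\le4D+e\int_{\mathcal S}a\,d\mu .
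\]
We split $\mathcal S$ according to whether two, one or none of $v',v_*'$ belong to $X$. In the last case $a\le e^2MM_*$ and $u(v)=1$. This gives
\[
\int_{\mathcal S}a\,d\mu\le C\eta(R)^2+C\eta(R)\int_{|v|\ge R_0/3}\vv M\,dv+C\gamma .
\]
The constants do not depend on $R_0$. We may therefore fix $R_0$ so large that
\begin{equation}\label{quad}
\eta(R)\le2\eta(R_0)+C(D+\gamma)+C\eta(R)^2\qquad(R\ge R_0).
\end{equation}

(ii) \emph{Bounded velocities.} Let $|v|\le R_0$. By Lemma \ref{elem}(2),(3), the set of $(v_*,\omega)$ with $v_*\in G$ and $u',u_*'<1$ has measure at least $c-C\gamma^{1/2}\ge c/2$ for $B\,d\omega dv_*$. On this set $cf(v)\le b\le\Delta+e^3MM_*$. Integrating over $v\in X$ with $|v|\le R_0$, we find $\eta(R_0)\le C(D+\gamma)$.

Since $\eta(R)$ is continuous and $D+\gamma$ is small, \eqref{quad} now implies $\eta(R)\le C(D+\gamma)$ for every $R$.
\end{proof}

Put $\psi=v1_{f>W}$. The expression $\psi+\psi_*-\psi'-\psi_*'$ vanishes outside the set $\mathcal M$ of collisions in which $f>W$ at one or more of the four velocities. By conservation of momentum, it only changes sign when $\psi$ is replaced by $v1_{f\le W}$. Symmetry therefore gives
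\begin{equation}\label{mixed}
S_1\le\int_{\mathcal M}|v|\,1_{f(v)\le W(v)}\,|a-b|\,d\mu .
\end{equation}

\begin{lemma}\label{near}
If $\eta\le1$, then $S_1\le C(D+\eta)$.
\end{lemma}
\begin{proof}
The part of \eqref{mixed} where $|\ln(a/b)|\ge\vv$ is at most $4D$. On the rest, $\max\{a,b\}\le e^{\vv}\min\{a,b\}$. Let $r=(1+|v|^2+|v_*|^2)^{1/2}\ge\vv$, which is invariant under the symmetries of $\mu$. We distinguish three cases according to the position of the pairs $(v,v_*)$ and $(v',v_*')$.

(a) \emph{One pair lies in $X\times X$.} The integral of $\min\{a,b\}$ over this set is at most $C\eta^2$. By the Cauchy--Schwarz inequality, the contribution is at most
\[
C\eta\Big(\int\vv^2e^{2\vv}W(v)f_*\,d\mu\Big)^{1/2}\le C\eta .
\]

(b) \emph{One pair lies in $X^c\times X^c$.} Then $\min\{a,b\}\le e^2MM_*$. By the definition of $\mathcal M$ and symmetry, the contribution is at most
\[
C\int re^rMM_*1_{f(v)>W(v)}\,d\mu\le C\int_{f>W}\sqrt M\,dv\le C\eta .
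\]

(c) \emph{Each pair has exactly one member in $X$.} We bound the integrand by the symmetric expression $r\max\{a,b\}$, restricted to $\max\{a,b\}\le e^r\min\{a,b\}$. We may then assume that $a\le b\le e^ra$, that $v,v'\in X$, and that $v_*,v_*'\notin X$. Fix $C_1$ such that $re^r\sqrt{M(\xi)}\le C$ whenever $|\xi|^2\ge C_1r$. If $|v_*|^2\ge C_1r$, then $rb\le Cf\sqrt{M_*}$. If $|v_*'|^2\ge C_1r$, then $rb\le Cf'\sqrt{M_*'}$. Each of these regions contributes at most $C\eta$.

In the remaining region we have $r\le C\vv$ and $r\le C(1+|v-v_*|)$. Moreover $B=|v_*'-v_*|\le2\sqrt{C_1r}$, and
\[
\int_{S^2}B\,1_{B\le2\sqrt{C_1r}}\,d\omega=2\pi\min\Big\{|v-v_*|,\frac{4C_1r}{|v-v_*|}\Big\}\le C .
\]
This region thus contributes at most $C\int_X\int\vv fM_*\,dv_*dv\le C\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $0<t\le1$. We use \eqref{ab} with $\tau=t\vv$ in \eqref{mixed}, and with $\tau=tu^3$ in $S_2$:
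\begin{equation}\label{St}
S_1\le\frac{4D}t+tI,\qquad S_2\le\frac{CD}t+Ct\min\Big\{I,\ N\int u^6\vv M\,dv\Big\}.
\end{equation}
Letting $t$ approach $\sqrt{D/(D+Y)}$, we also have
\begin{equation}\label{opt}
\inf_{0<t\le1}\Big\{\frac Dt+t(D+Y)\Big\}\le2\sqrt{D(D+Y)}\le C\big(D+D^{2/5}Y^{3/5}\big).
\end{equation}
So \eqref{key1} holds whenever $I\le C(D+Y)$. The left side of \eqref{key2} is bounded, so \eqref{key2} holds whenever its right side is bounded from below. We decrease $\varepsilon_0$ so that $G=\{1\le|v|\le2,\ u<1\}$ has measure at least $1$ when $\lambda\le\varepsilon_0$.

(a) \emph{The case $\lambda>\varepsilon_0$.} By Lemma \ref{det}, all eigenvalues of $A$ are bounded from below. Hence $Y\ge c$ and $E\le C+\operatorname{tr}A\le CY^2$. Now \eqref{Ibound} gives $I\le CY$, and both estimates follow.

(b) \emph{The case $\lambda\le\varepsilon_0<D$.} On $G$ we have $c\le f\le W$. Lemma \ref{elem}(1),(3) and \eqref{Ibound} give
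\[
N\le C\int_{v\in G}b\,d\mu\le C(D+I)\le C(1+D+Y)+C\ln^{30}(2+N).
\]
As $N$ is finite, $N\le C(1+D+Y)\le C(D+Y)$. Thus $I\le CN\le C(D+Y)$. Moreover, either $Y\ge1$ or $D/(1+N)\ge c$. Both estimates follow again.

(c) \emph{The case $\lambda,D\le\varepsilon_0$.} By Lemma \ref{tail}, $I\le CN\le C$. By Lemmas \ref{coer} and \ref{det}, $\int u^6\vv M\,dv\le C(D+Y)$. So $S_2$ is estimated by \eqref{St} and \eqref{opt}. From \eqref{St} we also get $S_1\le C\sqrt D$. Together with Lemmas \ref{tail} and \ref{near}, this yields
\[
S_1\le CD+C\min\{\sqrt D,\lambda^{18}\}\le CD+CD^{2/5}\lambda^{18/5}\le C\big(D+D^{2/5}Y^{3/5}\big).
\]
Finally, \eqref{key2} follows from $\|f-M\|_{L^1_1}\le\eta+C\int u\vv M\,dv$ and H\"older's inequality.
\end{proof}

\section{$F_n$ stays close to $M$ outside a set of bounded volume}
We return to the solutions $F_n$ of Proposition \ref{fixed}. From now on $\theta_n=\theta_n(F_n)$ and $u_n=u(F_n)$.

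\begin{proposition}\label{uniform}
For all $n$ and every ball $\mathcal B$ of radius $L$,
\begin{gather}
\int_{\Omega_n}Y(F_n)\,dx+\int_{\Omega_n}\int_{\R^3}u_n^6M\,dvdx\le C(H_b+H_b^6),\label{U1}\\
\int_{\Omega_n\cap\mathcal B}E(F_n)\,dx\le CL^3+CL(H_b+H_b^4).\label{U2}
\end{gather}
\end{proposition}
\begin{proof}
For fixed $v$, $g$ is a Lipschitz, piecewise smooth function of the value $f$, with
\[
|\partial_fg-1_{f>W}|\le4eMu^31_{u<1}.
\]
We have $h(f)\ge cMu^2$ for all $f$, and $h(f)\ge c\vv f$ for $f\ge W$. Therefore
\[
\vv\big\{g+|\partial_fg|\,|f-M|\big\}\le Ch(f).
\]
Let $A_n=A(F_n)$ in $\Omega_n$ and $A_n=0$ elsewhere. For a smooth vector field $\phi$ on $\R^3$ with $|\phi|\le1$, we integrate $v\cdot\nabla_x\{g(F_n)\,v\cdot\phi\}$ over $\Omega_n\times\R^3$ and use \eqref{approx}. We obtain
\[
\Big|\int A_n:\nabla\phi\,dx\Big|\le C\int_{\partial\Omega_n\times\R^3}h(F_n)|v\cdot\nn|\,dSdv+\frac Cn\mathcal H(F_n)+C\int_{\Omega_n}\theta_n(S_1+S_2)\,dx .
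\]
The last integral is finite, since $\theta_n\int|v|Q^\pm(F_n,F_n)\,dv\le Cn\|F_n\|_{L^1_2}$. Hence the divergence of $A_n$ is a measure of finite total variation $\Sigma$, and Lemma \ref{known}(1) gives
\[
\int_{\Omega_n}Y(F_n)\,dx\le C\Sigma^{3/2}.
\]
On the other hand, we use \eqref{entropy}, \eqref{key1}, $\theta_n\le1$ and H\"older's inequality to get
\[
\Sigma\le CH_b+CH_b^{2/5}\Big(\int_{\Omega_n}Y(F_n)\,dx\Big)^{3/5}\le CH_b+CH_b^{2/5}\Sigma^{9/10}.
\]
Since $9/10<1$, we conclude that $\Sigma\le C(H_b+H_b^4)$, whatever the size of $H_b$. This bounds the first term in \eqref{U1}. The second is bounded by \eqref{key2} and \eqref{entropy}, because $(1+N(F_n))^{-1}\le\theta_n$.

Finally, test the $i$-th row of $A_n$ with a nondecreasing function of $x_i$ that is bounded by $2L$ and has derivative $1$ on $\mathcal B$. This gives $\int_{\mathcal B}\operatorname{tr}A_n\,dx\le6L\Sigma$. As $E\le C+\operatorname{tr}A$, \eqref{U2} follows.
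\end{proof}

\section{$F_n$ converges to a mild solution}
In this section $\mathcal U$ is the intersection of $\Omega$ with an arbitrary ball, and $V=\{1/R\le|v|\le R\}$ with $R>1$ arbitrary. Constants may also depend on $\mathcal U$, $V$ and $H_b$. We put
\[
G_n^\pm=\frac{\theta_nQ^\pm(F_n,F_n)}{1+F_n},\qquad\ell_n=\ln(1+F_n).
\]
Then, uniformly for $v\in V$,
\begin{equation}\label{ren}
v\cdot\nabla_x\ell_n=G_n^+-G_n^-+O(1/n).
\end{equation}

\begin{proposition}\label{limit}
Along a subsequence, $F_n\to F$ almost everywhere, where $F(x,\cdot)\in L^1_2$ for almost every $x$. Moreover, $\theta_n\to1$ almost everywhere on $\{x:F(x,\cdot)\neq0\}$, and
\[
G_n^\pm\to\frac{Q^\pm(F,F)}{1+F}\quad\text{in }L^1(\mathcal U\times V).
\]
\end{proposition}

We have no uniform bound on the mass or the entropy of $F_n$. The following three lemmas take their place.

\begin{lemma}\label{equi}
The functions $T_n(x)=\int_V(G_n^++G_n^-)\,dv$ are bounded and uniformly integrable in $L^1(\mathcal U)$.
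\end{lemma}
\begin{proof}
For $v\in V$ we have $\min\{a,b\}/(1+f)\le C\min\{Wf_*,f'f_*'\}$. By \eqref{ab},
\begin{equation}\label{Tn}
T_n\le\frac4\tau\theta_nD(F_n)+Ce^\tau I(F_n)\qquad(\tau>0).
\end{equation}
By \eqref{Ibound} and Young's inequality, $I^{29/28}\le C(1+Y+E)$. So $I(F_n)$ is bounded in $L^{29/28}(\mathcal U)$, by Proposition \ref{uniform}. The lemma follows from \eqref{entropy}, since $\tau$ is arbitrary.
\end{proof}

For each integer $K\ge1$, it follows that $v\cdot\nabla_x\min\{F_n,K\}$ is bounded in $L^1(\mathcal U\times V)$. We apply Lemma \ref{known}(3) to a countable dense family of test functions and extract a diagonal subsequence. Then, for almost every $x$ and all $K$,
\begin{equation}\label{weak}
\min\{F_n(x,\cdot),K\}\rightharpoonup F^K(x,\cdot)\quad\text{weakly-$*$ in }L^\infty(\R^3).
\end{equation}
Define $F=\sup_KF^K$ and $Z_n=E(F_n)+\theta_nD(F_n)$. By \eqref{entropy} and \eqref{U2},
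\begin{equation}\label{Cheb}
|\{x\in\mathcal U:Z_n(x)>Z\}|\le C/Z\qquad(Z>0).
\end{equation}

\begin{lemma}\label{dich}
Fix $x$ satisfying \eqref{weak}, and a subsequence along which $Z_n(x)\le Z<\infty$. Write $f_n=F_n(x,\cdot)$ and $f=F(x,\cdot)$.

\emph{(1)} If $f=0$, then $T_n(x)\to0$.

\emph{(2)} If $f\ne0$, then $f\in L^1_2$ and $\theta_n(x)\to1$. Moreover, $\nu[f_n]\to\nu[f]$ and $Q^+(f_n,f_n)\to Q^+(f,f)$ in $L^1(V)$.
\end{lemma}
\begin{proof}
(1) Here $f_n\to0$ locally in measure, so $I(f_n)\to0$ by Lemma \ref{rev}. We let $n\to\infty$ and then $\tau\to\infty$ in \eqref{Tn}.

(2) Since $F^K\le KF^1$, we have $F^1(x,\cdot)\neq0$. Hence there is $\delta>0$ such that $P_n=\{|v_*|\le1/\delta,\ f_n(v_*)\ge\delta\}$ has measure at least $\delta$ for large $n$. Let $R'\ge1/\delta$. By Lemma \ref{det}, $|\{f_n>K\}|\le C(Z/K)^{3/5}$. By Lemma \ref{elem}(2),(3), we can thus choose $K$ independent of $n$ with the following property. For each $|v|\le R'$, the set of $(v_*,\omega)$ with $v_*\in P_n$ and $f_n(v'),f_n(v_*')\le K$ has measure at least $c_\delta$ for $B\,d\omega dv_*$. On this set $a\le K^2$ and $b\ge\delta f_n(v)$. Consequently,
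\begin{equation}\label{ui}
\int_{|v|\le R',\ f_n>s}f_n\,dv\le\frac{C_\delta D(f_n)}{\ln(\delta s/K^2)}\qquad(s\ge2K^2/\delta).
\end{equation}
Fixing $R'$ and $s$ and using $E(f_n)\le Z$, we find a constant $C'$, independent of $n$, with
\[
N(f_n)\le C'(1+D(f_n))\le C'\big(1+Z+ZN(f_n)/n\big).
\]
So $N(f_n)$ and $D(f_n)$ are bounded for large $n$, and $\theta_n(x)\to1$. Now \eqref{ui} and the energy bound show that $f_n$ is weakly relatively compact in $L^1_1$. By \eqref{weak}, $f_n\rightharpoonup f$ in $L^1_1$. This gives $f\in L^1_2$ and the convergence of $\nu[f_n]$.

The truncations $\min\{f_n,s\}1_{|v|\le s}$ approximate $f_n$ in $L^1_1$ as $s\to\infty$, uniformly in $n$. Also, $Q^+$ is a bounded bilinear map from $L^1_1\times L^1_1$ to $L^1$. By Lemma \ref{known}(4), $Q^+(f_n,f_n)$ is therefore relatively compact in $L^1(V)$. Its limit is $Q^+(f,f)$, since $\vv f_n\otimes\vs f_n$ converges narrowly.
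\end{proof}

\begin{lemma}\label{Cauchy}
The sequence $\ell_n$ is Cauchy in measure on $\mathcal U\times V$.
\end{lemma}
\begin{proof}
Let $\mathcal E_{n,k}$ be the positive part of $\operatorname{sgn}(\ell_n-\ell_k)\{(G_n^+-G_n^-)-(G_k^+-G_k^-)\}$. Then $\int_V\mathcal E_{n,k}\,dv\le T_n+T_k$. For $\alpha,\beta\ge0$, the function $s\mapsto(\alpha-\beta s)/(1+s)$ is nonincreasing on $[0,\infty)$. Hence we also have
\[
\mathcal E_{n,k}\le\big|\theta_nQ^+(F_n,F_n)-\theta_kQ^+(F_k,F_k)\big|+\big|\theta_n\nu[F_n]-\theta_k\nu[F_k]\big| .
\]
We use the first bound where $F(x,\cdot)=0$ and the second elsewhere. For every $Z$, Lemma \ref{dich} shows that $1_{Z_n,Z_k\le Z}\int_V\mathcal E_{n,k}\,dv\to0$ almost everywhere as $n,k\to\infty$. By \eqref{Cheb} and Lemma \ref{equi},
\begin{equation}\label{err}
\mathcal E_{n,k}\to0\quad\text{in }L^1(\mathcal U\times V),\text{ for every }\mathcal U .
\end{equation}

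Put $w=\min\{1,|\ell_n-\ell_k|\}$. Then $w\le u_n+u_k$, and $w=0$ on $\gamma_-$. Fix $T>0$ and take $n,k$ large. For almost every $(x,v)\in\mathcal U\times V$ and all $0<s<T$, \eqref{ren} gives
\[
w(x,v)\le1_{s<t_b}(u_n+u_k)(x-sv,v)+\int_0^{\min\{T,t_b\}}\mathcal E_{n,k}(x-tv,v)\,dt+CT\Big(\frac1n+\frac1k\Big).
\]
We average over $s$ and integrate over $\mathcal U\times V$. For fixed $y$ and $v\in V$, the set of $s$ with $y+sv\in\mathcal U$ has length at most $R\operatorname{diam}\mathcal U$. Thus \eqref{U1} yields
\[
\frac1T\int_0^T\!\!\int_{\mathcal U\times V}1_{s<t_b}\,u_n^6(x-sv,v)\,dvdxds\le\frac CT .
\]
By H\"older's inequality and \eqref{err}, $\limsup_{n,k\to\infty}\int_{\mathcal U\times V}w\le CT^{-1/6}$. Now let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
By Lemma \ref{Cauchy}, a subsequence of $F_n$ converges almost everywhere, and by \eqref{weak} its limit is $F$. Fatou's lemma gives $\liminf Z_n(x)<\infty$ for almost every $x$, so $F(x,\cdot)\in L^1_2$ by Lemma \ref{dich}. The same lemma and dominated convergence give, for every $Z$ and almost every $x$,
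\[
1_{Z_n\le Z}\int_V\Big|G_n^\pm-\frac{Q^\pm(F,F)}{1+F}\Big|dv\to0,\qquad1_{Z_n\le Z}\,1_{F(x,\cdot)\ne0}\,(1-\theta_n)\to0 .
\]
By \eqref{Cheb}, both convergences hold in measure on $\mathcal U$ without the factor $1_{Z_n\le Z}$. The first then holds in $L^1(\mathcal U)$, by Lemma \ref{equi} and Vitali's theorem. The second holds almost everywhere along a further subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $F$ be given by Proposition \ref{limit}. Note that $D(F)=0$ where $F(x,\cdot)=0$. Applying Fatou's lemma to \eqref{entropy} and \eqref{U2}, we obtain \eqref{m1} and \eqref{m3}. Applying it to \eqref{beams} and \eqref{U1}, we obtain
\[
\int_\Omega Y(F)\,dx\le C(H_b+H_b^6).
\]
Then \eqref{m2} follows from \eqref{key2}.

By Fubini's theorem and a last extraction, the following holds for almost every $v$ and almost every chord parallel to $v$. The functions $G_n^\pm$ converge in $L^1$ on bounded parts of the chord, and $\ell_n$ converges at almost every point of it. By \eqref{ren}, $\ell_n$ then converges uniformly on bounded parts of the chord, up to its endpoints. After a modification on a null set, $\ln(1+F)$ is therefore absolutely continuous there, with derivative $Q(F,F)/(1+F)$, and it equals $\ln(1+F_b)$ on $\gamma_-$. In particular, $F$ is bounded on bounded parts of the chord. Hence $Q^\pm(F,F)$ are integrable on them, and $F$ is absolutely continuous with derivative $Q(F,F)$.

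It remains to check the condition at infinity. Along chords,
\[
|v\cdot\nabla_xu^4|\le4eM^{-1}u^31_{u<1}|Q(F,F)|,\qquad u=u(F).
\]
Proposition \ref{key}, applied to $F(x,\cdot)$, gives
\[
\int_\Omega\int_{\R^3}\big\{|v|M^2|v\cdot\nabla_xu^4|+Mu^6\big\}dvdx\le C\int_\Omega\{D(F)+Y(F)\}\,dx<\infty .
\]
So on almost every unbounded chord, $u^4$ has bounded variation and $u^6$ is integrable. It follows that $u\to0$, that is, $F\to M(v)$, at each infinite end of the chord. Thus $F$ is a mild solution with all the stated properties.
\end{proof}

\end{document}
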